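\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tmix}{\tau_{\rm mix}}
\newcommand{\tv}{\mathrm{TV}}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{Cutoff for the Ising Glauber dynamics under the spectral condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Glauber dynamics for an Ising model on $n$ spins with a general interaction matrix $J$ and a general external field. The dynamics is known to mix in $O(n\log n)$ steps under the \emph{spectral condition} $\lambda_{\max}(J)-\lambda_{\min}(J)\le 1-\delta$, where $\delta>0$ is fixed. We prove that it has cutoff in this entire regime. From every initial configuration, the total variation distance falls from $1-\varepsilon$ to $\varepsilon$ within $(4n/\delta)\log(5/\varepsilon)$ steps. Nothing is assumed about the signs of the interactions, the underlying graph, or the field. The threshold $1$ and the order $n/\delta$ of the window are both optimal. The method also gives cutoff with window $O(n)$ for the Sherrington--Kirkpatrick model in an arbitrary field when $\beta\le 2/5$. The main step shows that the variance inequality of Eldan, Koehler and Zeitouni holds, with the same constant, for the law of the continuous-time dynamics at every time.
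\end{abstract}

\section{Introduction}

The Ising model is the basic example of a high-dimensional distribution with pairwise interactions, and it is used to describe magnets, spin glasses and neural networks. Given a symmetric matrix $J\in\R^{n\times n}$ and an external field $h\in\R^n$, it assigns to each configuration $x\in\Omega=\{-1,1\}^n$ the probability
\begin{equation}\label{eq:ising}
\mu(x)=\frac1Z\exp\Big(\frac12\langle x,Jx\rangle+\langle h,x\rangle\Big),
\end{equation}
where $Z$ is the partition function. The entries of $J$ may have either sign, and its diagonal does not affect $\mu$.

The standard algorithm for sampling from $\mu$ is the (heat-bath) \emph{Glauber dynamics}. One step from $x$ consists of the following:
\begin{enumerate}
\item Choose a site $i\in[n]$ uniformly at random.
\item Replace $x_i$ by a random sign with mean $m_i(x)=\tanh\big(h_i+\sum_{j\ne i}J_{ij}x_j\big)$.
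\end{enumerate}
Let $P$ be the transition matrix of this chain, which is reversible with respect to $\mu$. For $\varepsilon\in(0,1)$ put
\[
d_x(k)=\|P^k(x,\cdot)-\mu\|_{\tv},\qquad
\tau_x(\varepsilon)=\min\{k\ge0: d_x(k)\le\varepsilon\},\qquad
\tmix(\varepsilon)=\max_{x\in\Omega}\tau_x(\varepsilon).
\]

Classical criteria for rapid mixing, such as Dobrushin's, bound the sums $\sum_j|J_{ij}|$. They therefore miss the cancellations that occur in frustrated models. The \emph{spectral condition}
\begin{equation}\label{eq:spectral}
\lambda_{\max}(J)-\lambda_{\min}(J)\le1-\delta
\end{equation}
does capture them. It was introduced by Bauerschmidt and Bodineau~\cite{BB}. Eldan, Koehler and Zeitouni~\cite{EKZ} showed that it implies a spectral gap of at least $\delta/n$, and Anari, Jain, Koehler, Pham and Vuong~\cite{AJKPV} showed that it implies mixing in $O(n\log n/\delta)$ steps; see also~\cite{CE}. More recently, Wang~\cite{Wang} proved $O(n\log n)$ mixing for the Sherrington--Kirkpatrick (SK) model in any field when $\beta<1/2$. Guo, Spielman and Zhang~\cite{GSZ} bounded the gap under a one-sided spectral condition on the matrix with off-diagonal entries $\tanh J_{ij}$.

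These results leave open whether the convergence is abrupt. A sequence of chains has \emph{cutoff} if $\tmix(\varepsilon)/\tmix(1-\varepsilon)\to1$ for each fixed $\varepsilon\in(0,1/2)$, and the order of $\tmix(\varepsilon)-\tmix(1-\varepsilon)$ is called the \emph{window}. Peres proposed in 2004 that cutoff should occur whenever the product of the spectral gap and the mixing time diverges. This is false for general chains but is expected for natural ones (see~\cite{PS26}), and it predicts cutoff under~\eqref{eq:spectral}. We confirm the prediction for every such model.

\begin{theorem}\label{thm:main}
Let $\delta\in(0,1)$ and let $J$ be a symmetric matrix, with any diagonal, that satisfies~\eqref{eq:spectral}. For every $h\in\R^n$, $x\in\Omega$ and $\varepsilon\in(0,1/2)$,
\begin{equation}\label{eq:window}
\tau_x(\varepsilon)-\tau_x(1-\varepsilon)\le\frac{4n}{\delta}\log\frac5\varepsilon ,
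\end{equation}
and
\begin{equation}\label{eq:order}
\frac n2\log\frac{\varepsilon\delta n}{72}\le\tmix(1-\varepsilon)\le\tmix(\varepsilon)\le\frac{3n}{\delta}\log\frac{7n}{\varepsilon}.
\end{equation}
Consequently, along any sequence of such models with $\delta\log n\to\infty$, and in particular for fixed $\delta$, the Glauber dynamics has cutoff with window $O(n/\delta)$.
\end{theorem}

When the rows of $J$ have small Euclidean norm, the same proof goes beyond~\eqref{eq:spectral}. It then allows the operator norm $\|J\|$ to approach $1$, so the spectrum may have width close to $2$.

\begin{theorem}\label{thm:norm}
Let $\delta\in(0,1)$, let $J$ be symmetric with zero diagonal, and put $s=\max_i\sum_jJ_{ij}^2$. The conclusions of Theorem~\ref{thm:main} also hold if
\begin{equation}\label{eq:norm}
s\le\frac14\qquad\text{and}\qquad\frac{3\|J\|^2}{3-s}+\frac{5s}{3-2s}\le(1-\delta)^2 .
\end{equation}
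\end{theorem}

Both theorems are deterministic, so they apply to a disordered model as soon as its norms are known.

\begin{corollary}\label{cor:examples}
Fix $\beta>0$. In each of the following models there is a constant $\delta>0$ such that, with probability tending to one over $J$, the bounds~\eqref{eq:window} and~\eqref{eq:order} hold simultaneously for all external fields. In particular, there is cutoff with window $O(n)$.
\begin{enumerate}
\item The SK model, in which $J_{ii}=0$ and the $J_{ij}$, $i<j$, are independent $N(0,\beta^2/n)$ variables, when $\beta\le2/5$.
\item The Hopfield model $J=\frac\beta n\sum_{l\le\alpha n}\xi^l(\xi^l)^{\mathsf T}$, with $\alpha>0$ fixed and independent uniform patterns $\xi^l\in\Omega$, when $\beta(1+\sqrt\alpha)^2<1$.
\item Independent uniform $\pm\beta$ couplings on the edges of a random $d$-regular graph, with $d\ge3$ fixed, when $4\beta\sqrt{d-1}<1$.
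\end{enumerate}
\end{corollary}

Earlier cutoff theorems for the Ising model use additional structure. The complete graph was treated in~\cite{LLP,DLP}. Lubetzky and Sly proved cutoff on lattices~\cite{LS13,LS16}, for general high-temperature spin systems on graphs of sub-exponential growth~\cite{LS14}, and for the ferromagnet on any graph of maximum degree $d$ when $\beta d$ is below an absolute constant~\cite{LS17}. Pedrotti and Salez~\cite{PS25,PS26} obtained cutoff on bounded-degree graphs at sufficiently high temperature from the curvature estimates of~\cite{Ped}. For spin glasses, a recent preprint of OpenAI~\cite{OAI} proves cutoff for the zero-field Gaussian SK model at every $\beta<1$ and identifies its location. It explicitly leaves aside external fields and the cutoff window. Corollary~\ref{cor:examples} treats both, in a smaller range of $\beta$. To our knowledge, Theorem~\ref{thm:main} is the first cutoff theorem for Ising models that assumes only~\eqref{eq:spectral}.

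The location of the cutoff depends on $J$ and $h$, and we do not determine it beyond~\eqref{eq:order}. We also do not know whether the window is $O(n)$ throughout the larger regimes of~\cite{Wang,GSZ}.

Here is an outline of the argument. Pedrotti and Salez~\cite{PS26} showed that a continuous-time chain has a bounded window if its law at time $t$ satisfies a Poincar\'e inequality, uniformly in $t$. The usual way to prove such an inequality is the interpolation of Bakry and \'Emery~\cite{BE}. One writes the variance at time $T$ as the sum of the fluctuations created at earlier times, and shows that the dynamics damps the early ones. This requires following a weighted squared gradient along the evolution. The natural weights are the flip rates, which depend on the local fields $(Jx)_j$. Under~\eqref{eq:spectral} a local field can drift at speed of order $\sqrt n$, so these weights are difficult to control. Constant weights avoid that difficulty, but they are not comparable to the flip rates when the fields are large.

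Our new ingredient is a weight that depends on the history of the chain. We weight the derivative in direction $j$ by the conditional variance of spin $j$ given the \emph{whole past trajectory of the other spins}. This quantity solves an explicit filtering equation in which the drift of the local field never appears. The problem then reduces to a deterministic inequality for a quadratic form, which we prove under~\eqref{eq:spectral} with no loss in $\delta$.

\begin{remark}\label{rmk:sharp}
Theorem~\ref{thm:main} is sharp. For the Curie--Weiss model, $J=\frac\beta n\mathbf 1\mathbf 1^{\mathsf T}$ and $h=0$, the spectrum has width $\beta$. Ding, Lubetzky and Peres~\cite{DLP} proved that there is no cutoff at $\beta=1$, so the threshold cannot be raised. They also proved that the spectral gap is $(1+o(1))\delta/n$ for fixed $\beta=1-\delta$. Since $\tmix(\varepsilon)\ge(\mathrm{gap}^{-1}-1)\log\frac1{2\varepsilon}$ (see~\cite{LP}), letting $\varepsilon\to0$ shows that the factor $4n/\delta$ in~\eqref{eq:window} is optimal up to an absolute constant.
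\end{remark}

\section{Preliminaries}

This section fixes notation and introduces one parameter that covers the hypotheses of both theorems.

\subsection{Continuous time}

Write $x^i$ for $x$ with spin $i$ flipped, and $x_{-i}$ for the spins other than $i$. For $f:\Omega\to\R$ let
\[
\partial_if(x)=\tfrac12x_i\big(f(x)-f(x^i)\big).
\]
Neither $\partial_if$ nor $m_i$ depends on $x_i$. The continuous-time dynamics $(X_t)_{t\ge0}$ updates each site at rate one. Its semigroup is $H_t=e^{tL}$ with $L=n(P-I)$, that is,
\[
Lf(x)=\sum_ic_i(x)\big(f(x^i)-f(x)\big),\qquad c_i(x)=\frac{1-x_im_i(x)}2\in(0,1).
\]
We put $v_i=1-m_i^2=4c_i(1-c_i)$ and $\hat d_x(t)=\|H_t(x,\cdot)-\mu\|_{\tv}$.

Let $k\ge0$ be an integer and let $N$ be Poisson with mean $k$. Then $H_{k/n}=\sum_l\Pr(N=l)P^l$. Moreover $k$ is a median of $N$~\cite{Choi}, so $\Pr(N\le k)$ and $\Pr(N\ge k)$ are both at least $1/2$. Since $d_x$ is non-increasing and $\hat d_x(k/n)\le\E[d_x(N)]$,
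\begin{equation}\label{eq:poisson}
d_x(k)\le1-\varepsilon\quad\Longrightarrow\quad\hat d_x(k/n)\le1-\varepsilon/2 .
\end{equation}

\subsection{Variance and total variation}

For a probability measure $\nu$ on $\Omega$ write $\nu(f)=\E_\nu[f]$ and
\[
\mathcal E_\nu(f)=\sum_j\E_\nu\big[\Var_\nu(f\mid x_{-j})\big].
\]
For the Gibbs measure, $\mathcal E_\mu(f)=\langle f,-Lf\rangle_\mu$. For a product measure $\nu$, the Efron--Stein inequality states that $\Var_\nu(f)\le\mathcal E_\nu(f)$. The next lemma is a form of the interpolation lemma in~\cite{PS26}.

\begin{lemma}\label{lem:overlap}
For every probability measure $\nu$ and every function $f$ on $\Omega$,
\[
\sqrt{1-\|\nu-\mu\|_{\tv}}\;|\nu(f)-\mu(f)|\le\sqrt{\Var_\nu(f)}+\sqrt{\Var_\mu(f)} .
\]
\end{lemma}

\begin{proof}
The measure $\omega=\min\{\nu,\mu\}$ has mass $1-\|\nu-\mu\|_{\tv}$. Apply the triangle inequality in $L^2(\omega)$ to the constant function $(f-\mu(f))-(f-\nu(f))$, and use $\omega\le\mu$ and $\omega\le\nu$.
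\end{proof}

\subsection{Interaction parameter}\label{subsec:rho}

Let $J^\circ$ be $J$ with its diagonal set to zero, and let $s_i=\sum_{j\ne i}J_{ij}^2$. If some $s_i$ exceeds $1/4$, put $\rho(J)=\infty$. Otherwise let $\rho(J)$ be the smallest $\rho\ge0$ such that
\begin{equation}\label{eq:rho}
\sum_i\frac{3}{3-s_i}(J^\circ u)_i^2+\sum_j\frac{5s_j}{3-2s_j}u_j^2\le\rho^2\sum_ju_j^2\qquad\text{for all }u\in\R^n.
\end{equation}
Condition~\eqref{eq:norm} clearly implies $\rho(J)\le1-\delta$. By the first of the following two facts, so does~\eqref{eq:spectral}. Both facts are elementary and are proved in Appendix~\ref{app:facts}.

\begin{fact}\label{fact:width}
If $\lambda_{\max}(J)-\lambda_{\min}(J)\le1$, then $\rho(J)\le\lambda_{\max}(J)-\lambda_{\min}(J)$.
\end{fact}

\begin{fact}\label{fact:scalar}
Let $a\in\R$ and $0<|y|\le1$. Put $m=\tanh a$, $v=1-m^2$ and $\kappa=\frac{\sinh y}{y}\sech(a-y)$. Then
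\[
\frac{(\kappa-\sqrt v)^2}{y^2\,(m^2+v/12)}+\frac{1+|m|}2\,\kappa^2\le\frac{10}{6-y^2}.
\]
\end{fact}

\section{Proof of main result: cutoff when $\rho(J)<1$}\label{sec:main}

From now on, $h$ is arbitrary, $\delta\in(0,1)$, and
\begin{equation}\label{eq:standing}
\rho(J)\le1-\delta .
\end{equation}
By Section~\ref{subsec:rho}, both theorems follow once~\eqref{eq:window} and~\eqref{eq:order} are proved under this assumption. We use three lemmas. The first is the heart of the paper.

\begin{lemma}\label{lem:variance}
Let $\nu_0$ be a product measure on $\Omega$, for example a point mass, and let $\nu_t=\nu_0H_t$. For every $f:\Omega\to\R$ and all $t,r\ge0$,
\begin{align}
\delta\,\Var_{\nu_t}(f)&\le\mathcal E_{\nu_t}(f),\label{eq:tensor}\\
\Var_{\nu_t}(H_rf)&\le e^{-\delta r}\,\Var_{\nu_{t+r}}(f).\label{eq:decay}
\end{align}
\end{lemma}

Since $\nu_t\to\mu$ and $\mu$ has full support, letting $t\to\infty$ gives
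\begin{equation}\label{eq:equil}
\delta\,\Var_\mu(f)\le\mathcal E_\mu(f)\qquad\text{and}\qquad\Var_\mu(H_rf)\le e^{-\delta r}\,\Var_\mu(f).
\end{equation}
Under~\eqref{eq:spectral}, the first of these is the theorem of~\cite{EKZ}.

The second lemma takes us back from continuous to discrete time. The third shows that the mixing time is large compared with the window.

\begin{lemma}\label{lem:transfer}
For all $x\in\Omega$ and all integers $k\ge0$ and $\ell\ge n/\delta$, we have
$d_x(k+\ell)\le2\hat d_x(k/n)+e^{-\delta\ell/n}$.
\end{lemma}

\begin{lemma}\label{lem:lower}
For every $\varepsilon\in(0,1/2)$, we have $\tmix(1-\varepsilon)\ge\frac n2\log\frac{\varepsilon\delta n}{72}$.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:norm}]
We start with the window, using the argument of~\cite{PS26} for the continuous-time step. Fix $x$ and let $k=\tau_x(1-\varepsilon)$, $t=k/n$ and $\nu_t=H_t(x,\cdot)$. By~\eqref{eq:poisson}, $\|\nu_t-\mu\|_{\tv}\le1-\varepsilon/2$. For $A\subseteq\Omega$, the function $H_r\mathbf 1_A$ has variance at most $e^{-\delta r}/4$ under both $\nu_t$ and $\mu$, by~\eqref{eq:decay} and~\eqref{eq:equil}. Applying Lemma~\ref{lem:overlap} to it and maximizing over $A$ gives
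\[
\hat d_x(t+r)\le\sqrt{2/\varepsilon}\;e^{-\delta r/2}.
\]
Choose
\[
k'=\Big\lceil\frac n\delta\log\frac{32}{\varepsilon^3}\Big\rceil,\qquad
\ell=\Big\lceil\frac n\delta\log\frac2\varepsilon\Big\rceil\ge\frac n\delta .
\]
Then $\hat d_x((k+k')/n)\le\varepsilon/4$, and Lemma~\ref{lem:transfer} gives $d_x(k+k'+\ell)\le\varepsilon$. This proves~\eqref{eq:window}, because
\[
k'+\ell\le\frac n\delta\Big(\log\frac{64}{\varepsilon^4}+2\Big)\le\frac{4n}\delta\log\frac5\varepsilon .
\]

The lower bound in~\eqref{eq:order} is Lemma~\ref{lem:lower}. For the upper bound, note that the uniform measure on $\{x,x^j\}$ is a product measure. Applying~\eqref{eq:decay} to it, with $t=0$ and $f=\mathbf 1_A$, gives $|H_r(x,A)-H_r(x^j,A)|\le e^{-\delta r/2}$. Any two configurations differ by at most $n$ flips, so $\hat d_x(r)\le ne^{-\delta r/2}$ for all $x$. With the same $\ell$, Lemma~\ref{lem:transfer} yields
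\[
\tmix(\varepsilon)\le\Big\lceil\frac{2n}\delta\log\frac{4n}\varepsilon\Big\rceil+\ell\le\frac{3n}\delta\log\frac{7n}\varepsilon .
\]

Finally, \eqref{eq:window} is uniform in $x$, so its right-hand side also bounds $\tmix(\varepsilon)-\tmix(1-\varepsilon)$. By~\eqref{eq:order}, this is $o(\tmix(1-\varepsilon))$ when $\delta\log n\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
All limits below are in probability. In the SK model, $\|J\|\to2\beta$~\cite{BS}, and $s\to\beta^2$ by chi-squared concentration and a union bound over the rows. The left-hand side of the second inequality in~\eqref{eq:norm} therefore tends to
\[
\frac{12\beta^2}{3-\beta^2}+\frac{5\beta^2}{3-2\beta^2},
\]
which is less than $0.98$ for $\beta\le2/5$. Theorem~\ref{thm:norm} applies. In the Hopfield model, $J$ is positive semidefinite and $\|J\|\to\beta(1+\sqrt\alpha)^2$~\cite{BS}. In the third model, $\|J\|\le2\beta\sqrt{d-1}+o(1)$~\cite{MOP}. Theorem~\ref{thm:main} applies in these two cases.
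\end{proof}

It remains to prove the three lemmas. Lemma~\ref{lem:variance} is proved in Section~\ref{sec:fluct}, and Lemmas~\ref{lem:transfer} and~\ref{lem:lower} are proved in Section~\ref{sec:discrete}.

\section{Fluctuations out of equilibrium}\label{sec:fluct}

Let $X_0\sim\nu_0$, and fix $T>0$ and $f:\Omega\to\R$. For $t\in[0,T]$ put $f_t=H_{T-t}f$, so that $\frac{d}{dt}f_t=-Lf_t$ and $f_t(X_t)$ is a martingale. For a site $j$, let $\mathcal G^j_t$ be the $\sigma$-field generated by the trajectories on $[0,t]$ of all spins other than $j$. Define
\[
z_j=\E[X_t(j)\mid\mathcal G_t^j],\qquad w_j=1-z_j^2,\qquad g_j=\partial_jf_t(X_t),\qquad u_j=w_jg_j .
\]
We suppress $t$ in this notation, and functions on $\Omega$ are evaluated at $X_t$ unless another argument is shown. These four variables, as well as $m_j$, are $\mathcal G_t^j$-measurable. We will compare
\[
V(t)=\Var\big(f_t(X_t)\big)\qquad\text{and}\qquad
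\Phi(t)=\sum_j\E[w_jg_j^2]=\sum_j\E\big[\Var\big(f_t(X_t)\mid\mathcal G^j_t\big)\big].
\]

Let $M(x)$ be the matrix with entries $M_{ij}=\partial_jm_i(x)$; its diagonal is zero. The first lemma below bounds the growth of $\Phi$ from below and requires no assumption on $J$. The second is where~\eqref{eq:standing} enters.

\begin{lemma}\label{lem:drift}
For each $j$, the function $t\mapsto\E[w_jg_j^2]$ is absolutely continuous on $[0,T]$, and for almost every $t$,
\[
\frac d{dt}\E[w_jg_j^2]\ge\E\Big[2(1-z_jm_j)g_j^2-2\sum_ig_iM_{ij}u_j-\sum_i\frac{M_{ij}^2u_j^2}{4c_i}\Big].
\]
\end{lemma}

\begin{lemma}\label{lem:form}
At every configuration $x\in\Omega$, and for every vector $u\in\R^n$,
\[
\sum_i\frac{(Mu)_i^2}{v_i}+\sum_{i,j}\frac{M_{ij}^2u_j^2}{4c_i}\le(1-\delta)^2\sum_ju_j^2 .
\]
\end{lemma}

We first deduce Lemma~\ref{lem:variance} from these two statements.

\begin{proof}[Proof of Lemma~\ref{lem:variance}]
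When spin $j$ flips, the martingale $f_t(X_t)$ jumps by $\pm2g_j$. Hence
\begin{equation}\label{eq:Vprime}
V'(t)=\sum_j\E[4c_jg_j^2]=\sum_j\E\big[2(1-z_jm_j)g_j^2\big],
\end{equation}
where the second equality follows by conditioning the $j$-th term on $\mathcal G_t^j$. We also have
\begin{equation}\label{eq:weights}
v_j+w_j=2-m_j^2-z_j^2\le2(1-z_jm_j).
\end{equation}
Use $2g_i(Mu)_i\le(1-\delta)v_ig_i^2+\frac{(Mu)_i^2}{(1-\delta)v_i}$, then Lemma~\ref{lem:form}, and then $u_j^2\le w_jg_j^2$. This gives, pointwise,
\begin{align*}
2\sum_ig_i(Mu)_i+\sum_{i,j}\frac{M_{ij}^2u_j^2}{4c_i}
&\le(1-\delta)\sum_iv_ig_i^2+\frac1{1-\delta}\Big(\sum_i\frac{(Mu)_i^2}{v_i}+\sum_{i,j}\frac{M_{ij}^2u_j^2}{4c_i}\Big)\\
&\le(1-\delta)\sum_j(v_j+w_j)g_j^2 .
\end{align*}
By~\eqref{eq:Vprime} and~\eqref{eq:weights}, the expectation of the last line is at most $(1-\delta)V'(t)$. Summing Lemma~\ref{lem:drift} over $j$ therefore gives $\Phi'\ge\delta V'$ almost everywhere. The Efron--Stein inequality gives $\Phi(0)=\mathcal E_{\nu_0}(f_0)\ge V(0)$, and so
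\begin{equation}\label{eq:PhiV}
\Phi(t)\ge\delta V(t)\qquad\text{for all }t\in[0,T].
\end{equation}

The spins of $X_T$ other than $j$ are $\mathcal G_T^j$-measurable, and conditioning on more information lowers the expected conditional variance. Thus $\Phi(T)\le\mathcal E_{\nu_T}(f)$, and~\eqref{eq:PhiV} at $t=T$ proves~\eqref{eq:tensor}.

Next, \eqref{eq:Vprime}, \eqref{eq:weights} and~\eqref{eq:PhiV} show that $V'\ge\Phi\ge\delta V$. Hence $V(t)\le e^{-\delta(T-t)}V(T)$, which is~\eqref{eq:decay} with $T=t+r$.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:drift} and~\ref{lem:form}}

\begin{proof}[Proof of Lemma~\ref{lem:drift}]
Fix $j$ and abbreviate $z=z_j$, $w=w_j$ and $g=g_j$. Let $\pi^\pm=(1\pm z)/2$, so that $w=4\pi^+\pi^-$. For a function $\varphi$ on $\Omega$, let $\varphi^\pm$ be its value at $X_t$ with spin $j$ set to $\pm1$, and put
\[
\bar\varphi=\pi^+\varphi^++\pi^-\varphi^-=\E[\varphi(X_t)\mid\mathcal G_t^j],\qquad
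\tilde\varphi=\pi^-\varphi^++\pi^+\varphi^- .
\]
Direct expansion gives the identities
\begin{equation}\label{eq:identities}
\bar\varphi+\tilde\varphi=\varphi^++\varphi^-,\qquad
\bar\varphi\tilde\varphi-\varphi^+\varphi^-=w(\partial_j\varphi)^2,\qquad
\partial_j(\varphi\psi)=\tilde\varphi\,\partial_j\psi+\bar\psi\,\partial_j\varphi .
\end{equation}

\emph{Evolution of $w$.} We use the standard filter for a hidden Markov chain with point process observations (see~\cite{Bremaud}), and recall its derivation. Call the spins other than $j$ \emph{observed}. Let $p^\pm$ be the joint density of the observed trajectory on $[0,t]$ and the event $X_t(j)=\pm1$. The density is taken with respect to counting measure on the initial values and flipped sites, and Lebesgue measure on the flip times. Between observed flips, the forward equation reads
\[
\frac{dp^\pm}{dt}=\frac{1\pm m_j}2(p^++p^-)-p^\pm-p^\pm\sum_{i\ne j}c_i^\pm ,
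\]
and an observed flip at $i$ multiplies $p^\pm$ by $c_i^\pm$. Here and below, the factors at a flip are evaluated just before it. By Bayes' rule, $\pi^\pm=p^\pm/(p^++p^-)$. Hence, between observed flips,
\[
\frac{d\pi^\pm}{dt}=\pm\frac{m_j-z}2-\pi^\pm\sum_{i\ne j}(c_i^\pm-\bar c_i),
\]
and a flip at $i\ne j$ multiplies $\pi^\pm$ by $c_i^\pm/\bar c_i$. For $w=4\pi^+\pi^-$ we obtain
\begin{equation}\label{eq:w}
\frac{dw}{dt}=-2z(m_j-z)+w\sum_{i\ne j}(\bar c_i-\tilde c_i),
\qquad\quad
w\mapsto w\,\frac{c_i^+c_i^-}{\bar c_i^{\,2}}\ \text{ at a flip of }i\ne j.
\end{equation}

\emph{Evolution of $g$.} A flip at $i\ne j$ replaces $g$ by $g^{(i)}=\partial_jf_t(X_t^i)$. Between observed flips, $dg/dt=-\partial_jLf_t$. To compute this, write $Lf_t=\sum_ic_i\Delta_i$ with $\Delta_i(x)=f_t(x^i)-f_t(x)=-2x_i\partial_if_t(x)$. The term $i=j$ equals $(m_j-x_j)\partial_jf_t$, so $\partial_j(c_j\Delta_j)=-g$. For $i\ne j$ we have
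\[
\partial_j\Delta_i=g^{(i)}-g,\qquad \partial_jc_i=-\tfrac12X_t(i)M_{ij},\qquad\bar\Delta_i=-2X_t(i)\bar g_i .
\]
The product rule in~\eqref{eq:identities} now gives
\begin{equation}\label{eq:g}
\frac{dg}{dt}=g-\sum_{i\ne j}\Big(\tilde c_i\,(g^{(i)}-g)+M_{ij}\bar g_i\Big).
\end{equation}

\emph{Evolution of $wg^2$.} This process is bounded, has a bounded derivative between observed flips, and does not jump when spin $j$ flips. Flips at $i\ne j$ have intensity $c_i(X_t)$. The size of the resulting jump is determined by the observed trajectory, so in expectation the intensity can be replaced by $\bar c_i$. Consequently $\E[wg^2]$ is absolutely continuous, and its derivative is the expectation of
\[
g^2\frac{dw}{dt}+2wg\frac{dg}{dt}+\sum_{i\ne j}\bar c_i\Big(w\frac{c_i^+c_i^-}{\bar c_i^{\,2}}(g^{(i)})^2-wg^2\Big).
\]
Substitute~\eqref{eq:w} and~\eqref{eq:g}, and note that $2w-2z(m_j-z)=2(1-zm_j)$. The expression becomes
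\begin{equation}\label{eq:exact}
2(1-zm_j)g^2-2wg\sum_{i\ne j}M_{ij}\bar g_i
+w\sum_{i\ne j}\Big(\tilde c_ig^2-2\tilde c_i\,g\,g^{(i)}+\frac{c_i^+c_i^-}{\bar c_i}(g^{(i)})^2\Big).
\end{equation}
The last bracket is a quadratic in $g^{(i)}$ with positive leading coefficient. By the second identity in~\eqref{eq:identities}, its minimum is
\[
\Big(\tilde c_i-\frac{\tilde c_i^{\,2}\,\bar c_i}{c_i^+c_i^-}\Big)g^2
=-\frac{\tilde c_i}{c_i^+c_i^-}\,w(\partial_jc_i)^2g^2
=-\Big(\frac{\pi^+}{c_i^+}+\frac{\pi^-}{c_i^-}\Big)\frac{wM_{ij}^2g^2}4 .
\]
The factor in parentheses on the right is $\E[1/c_i\mid\mathcal G_t^j]$. Since $u_j=wg$ and $M_{ij}$ are $\mathcal G_t^j$-measurable, \eqref{eq:exact} is at least
\[
\E\Big[2(1-zm_j)g^2-2\sum_ig_iM_{ij}u_j-\sum_i\frac{M_{ij}^2u_j^2}{4c_i}\;\Big|\;\mathcal G_t^j\Big].
\]
Taking expectations completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:form}]
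We bound the contribution of each row $i$. If $s_i=0$, row $i$ of $M$ vanishes, so assume $s_i>0$. Within this row, sums over $j$ run over the indices $j\ne i$ with $J_{ij}\ne0$; the other entries of the row are zero. Put
\[
a=h_i+(J^\circ x)_i,\qquad y_j=2J_{ij}x_j,\qquad \kappa_j=\frac{\sinh y_j}{y_j}\sech(a-y_j).
\]
Then $m_i=\tanh a$, $\sqrt{v_i}=\sech a$, and $y_j^2=4J_{ij}^2\le4s_j\le1$. Moreover,
\[
M_{ij}=\frac{x_j}2\big(\tanh a-\tanh(a-y_j)\big)=\frac{x_j\sinh y_j}{2\cosh a\,\cosh(a-y_j)}=\sqrt{v_i}\,J_{ij}\kappa_j .
\]
As $v_i=4c_i(1-c_i)$, it follows that
\begin{equation}\label{eq:diagterm}
\frac{M_{ij}^2}{4c_i}=(1-c_i)J_{ij}^2\kappa_j^2\le\frac{1+|m_i|}2J_{ij}^2\kappa_j^2 .
\end{equation}

Next write
\[
\frac{(Mu)_i}{\sqrt{v_i}}=\sqrt{v_i}\,(J^\circ u)_i+e_i,\qquad e_i=\sum_jJ_{ij}(\kappa_j-\sqrt{v_i})u_j .
\]
By Cauchy--Schwarz, $e_i^2\le s_i\sum_j(\kappa_j-\sqrt{v_i})^2u_j^2$. We also use Cauchy--Schwarz in the form
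\begin{equation}\label{eq:cs}
\frac{(p+q)^2}{\alpha+\alpha'}\le\frac{p^2}\alpha+\frac{q^2}{\alpha'}\qquad(\alpha,\alpha'>0).
\end{equation}
Take $\alpha=v_i(1-s_i/3)$ and $\alpha'=m_i^2+v_is_i/3$, which sum to one. This gives
\[
\frac{(Mu)_i^2}{v_i}\le\frac3{3-s_i}(J^\circ u)_i^2+\frac{s_i}{m_i^2+v_is_i/3}\sum_j(\kappa_j-\sqrt{v_i})^2u_j^2 .
\]
The coefficient of the sum is non-decreasing in $s_i$, so we may replace $s_i$ there by $1/4$. Writing $1/4=J_{ij}^2/y_j^2$ and adding~\eqref{eq:diagterm}, we get
\[
\frac{(Mu)_i^2}{v_i}+\sum_j\frac{M_{ij}^2u_j^2}{4c_i}
\le\frac3{3-s_i}(J^\circ u)_i^2+\sum_jJ_{ij}^2u_j^2\Big[\frac{(\kappa_j-\sqrt{v_i})^2}{y_j^2(m_i^2+v_i/12)}+\frac{1+|m_i|}2\kappa_j^2\Big].
\]
By Fact~\ref{fact:scalar}, the square bracket is at most $10/(6-y_j^2)\le5/(3-2s_j)$. Now sum over $i$ and use $\sum_{i\ne j}J_{ij}^2=s_j$. The total is at most the left-hand side of~\eqref{eq:rho}, and~\eqref{eq:standing} finishes the proof.
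\end{proof}

\section{Discrete-time chain}\label{sec:discrete}

We prove Lemma~\ref{lem:transfer} with a maximal function, a device used in the study of cutoff by Basu, Hermon and Peres~\cite{BHP}. In our setting the maximal function can be bounded directly.

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
Put $\gamma=\delta/n$. The operator $P$ is an average of orthogonal projections in $L^2(\mu)$. Together with~\eqref{eq:equil}, this shows that its eigenvalues on mean-zero functions lie in $[0,1-\gamma]$. Fix $A\subseteq\Omega$ and let
\[
\varphi=\mathbf 1_A-\mu(A),\qquad\varphi^*=\sup_{l\ge\ell}|P^l\varphi| .
\]
Then $\|\varphi\|_{L^2(\mu)}\le1/2$ and $0\le\varphi^*\le1$. Since $P^l\varphi\to0$, telescoping gives $\varphi^*\le\sum_{l\ge\ell}|P^l(I-P)\varphi|$. For $l\ge1/\gamma$, the function $\lambda\mapsto\lambda^l(1-\lambda)$ is increasing on $[0,1-\gamma]$. Therefore
\[
\mu(\varphi^*)\le\sum_{l\ge\ell}\|P^l(I-P)\varphi\|_{L^2(\mu)}\le\frac12\sum_{l\ge\ell}\gamma(1-\gamma)^l\le\frac12e^{-\gamma\ell}.
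\]

For each $0\le l\le k$ we have $|P^{k+\ell}\varphi(x)|=|P^l(P^{k+\ell-l}\varphi)(x)|\le P^l\varphi^*(x)$. Multiply by $\Pr(N=l)$, where $N$ is Poisson with mean $k$, and sum over $l\le k$. As $\Pr(N\le k)\ge1/2$,
\[
\tfrac12|P^{k+\ell}\varphi(x)|\le H_{k/n}\varphi^*(x)\le\hat d_x(k/n)+\mu(\varphi^*).
\]
Maximizing over $A$ proves the lemma.
\end{proof}

\subsection{Lower bound on the mixing time}

We distinguish the chain from $\mu$ by a linear statistic. The field is arbitrary, so some spins may be almost frozen under $\mu$, and these are treated separately.

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
Let $t=\tmix(1-\varepsilon)/n$. By~\eqref{eq:poisson}, $\hat d_x(t)\le1-\varepsilon/2$ for all $x$. Choose $b\in\Omega$ such that $p_i:=\mu(\{y:y_i=b_i\})\le1/2$ for every $i$, and put
\[
q_i(x)=\Pr(X_t(i)=b_i\mid X_0=x),\qquad R_i(x)=\frac{(q_i(x)-p_i)^2}{q_i(x)+p_i},\qquad R(x)=\sum_iR_i(x).
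\]

We first bound $R$ from above. Fix $x$, let $\nu=H_t(x,\cdot)$, and consider
\[
\varphi(y)=\sum_i\theta_i\mathbf 1\{y_i=b_i\},\qquad\theta_i=\frac{q_i(x)-p_i}{q_i(x)+p_i}.
\]
Then $\nu(\varphi)-\mu(\varphi)=R(x)$. Also $\mathcal E_\nu(\varphi)\le\sum_i\theta_i^2q_i(x)$ and $\mathcal E_\mu(\varphi)\le\sum_i\theta_i^2p_i$. By~\eqref{eq:tensor} and~\eqref{eq:equil}, $\Var_\nu(\varphi)+\Var_\mu(\varphi)\le R(x)/\delta$. Lemma~\ref{lem:overlap} then gives $\frac\varepsilon2R(x)^2\le2R(x)/\delta$, so
\begin{equation}\label{eq:R}
\max_xR(x)\le\frac4{\varepsilon\delta}.
\end{equation}

For a bound from below, let $S=\{i:p_i<e^{-t}/2\}$. Site $i$ is not updated by time $t$ with probability $e^{-t}$. For $i\in S$ we thus have $q_i(b)\ge e^{-t}>2p_i$, and so $R_i(b)\ge q_i(b)/6\ge e^{-2t}/6$.

Now let $i\notin S$. Put $\varphi_i(x)=\mathbf 1\{x_i=b_i\}-p_i$ and $r_i=\E_\mu[q_i\mid x_i=b_i]-p_i$. Since $\varphi_i$ depends on one spin, $\mathcal E_\mu(\varphi_i)\le\Var_\mu(\varphi_i)$. The spectral theorem and Jensen's inequality give
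\[
p_ir_i=\langle\varphi_i,H_t\varphi_i\rangle_\mu\ge\Var_\mu(\varphi_i)\exp\Big(-t\,\frac{\mathcal E_\mu(\varphi_i)}{\Var_\mu(\varphi_i)}\Big)\ge p_i(1-p_i)e^{-t}.
\]
So both $p_i$ and $r_i$ are at least $e^{-t}/2$. The map $q\mapsto(q-p_i)^2/(q+p_i)$ is convex, and Jensen's inequality on the event $\{x_i=b_i\}$ yields
\[
\mu(R_i)\ge\frac{p_ir_i^2}{2p_i+r_i}\ge\frac{e^{-2t}}{12}.
\]
The last step uses that the middle expression is increasing in both $p_i$ and $r_i$.

Combining the two cases with~\eqref{eq:R},
\[
n=|S|+(n-|S|)\le6e^{2t}R(b)+12e^{2t}\mu(R)\le\frac{72\,e^{2t}}{\varepsilon\delta},
\]
which rearranges to the stated bound.
\end{proof}

\begin{thebibliography}{AJKPV22}

\bibitem[AJKPV22]{AJKPV}
N.~Anari, V.~Jain, F.~Koehler, H.~T. Pham and T.-D. Vuong.
Entropic independence: optimal mixing of down-up random walks.
In \emph{Proceedings of STOC}, 2022.

\bibitem[BB19]{BB}
R.~Bauerschmidt and T.~Bodineau.
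A very simple proof of the LSI for high temperature spin systems.
\emph{J. Funct. Anal.} 276, 2019.

\bibitem[B\'E85]{BE}
D.~Bakry and M.~\'Emery.
Diffusions hypercontractives.
In \emph{S\'eminaire de probabilit\'es XIX}, Lecture Notes in Math. 1123, Springer, 1985.

\bibitem[BHP17]{BHP}
R.~Basu, J.~Hermon and Y.~Peres.
Characterization of cutoff for reversible Markov chains.
\emph{Ann. Probab.} 45, 2017.

\bibitem[Br\'e81]{Bremaud}
P.~Br\'emaud.
\emph{Point Processes and Queues: Martingale Dynamics}.
Springer, 1981.

\bibitem[BS10]{BS}
Z.~Bai and J.~W. Silverstein.
\emph{Spectral Analysis of Large Dimensional Random Matrices}.
Second edition, Springer, 2010.

\bibitem[CE22]{CE}
Y.~Chen and R.~Eldan.
Localization schemes: a framework for proving mixing bounds for Markov chains.
In \emph{Proceedings of FOCS}, 2022.

\bibitem[Cho94]{Choi}
K.~P. Choi.
On the medians of gamma distributions and an equation of Ramanujan.
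\emph{Proc. Amer. Math. Soc.} 121, 1994.

\bibitem[DLP09]{DLP}
J.~Ding, E.~Lubetzky and Y.~Peres.
The mixing time evolution of Glauber dynamics for the mean-field Ising model.
\emph{Comm. Math. Phys.} 289, 2009.

\bibitem[EKZ22]{EKZ}
R.~Eldan, F.~Koehler and O.~Zeitouni.
A spectral condition for spectral gap: fast mixing in high-temperature Ising models.
\emph{Probab. Theory Related Fields} 182, 2022.

\bibitem[GSZ26]{GSZ}
H.~Guo, D.~A. Spielman and X.~Zhang.
Subgaussian vector balancing by an Ising model.
arXiv:2610.18639, 2026.

\bibitem[LLP10]{LLP}
D.~A. Levin, M.~J. Luczak and Y.~Peres.
Glauber dynamics for the mean-field Ising model: cut-off, critical power law, and metastability.
\emph{Probab. Theory Related Fields} 146, 2010.

\bibitem[LP17]{LP}
D.~A. Levin and Y.~Peres.
\emph{Markov Chains and Mixing Times}.
Second edition, American Mathematical Society, 2017.

\bibitem[LS13]{LS13}
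E.~Lubetzky and A.~Sly.
Cutoff for the Ising model on the lattice.
\emph{Invent. Math.} 191, 2013.

\bibitem[LS14]{LS14}
E.~Lubetzky and A.~Sly.
Cutoff for general spin systems with arbitrary boundary conditions.
\emph{Comm. Pure Appl. Math.} 67, 2014.

\bibitem[LS16]{LS16}
E.~Lubetzky and A.~Sly.
Information percolation and cutoff for the stochastic Ising model.
\emph{J. Amer. Math. Soc.} 29, 2016.

\bibitem[LS17]{LS17}
E.~Lubetzky and A.~Sly.
Universality of cutoff for the Ising model.
\emph{Ann. Probab.} 45, 2017.

\bibitem[MOP20]{MOP}
S.~Mohanty, R.~O'Donnell and P.~Paredes.
Explicit near-Ramanujan graphs of every degree.
In \emph{Proceedings of STOC}, 2020.

\bibitem[Ope26]{OAI}
OpenAI.
Cutoff throughout the high-temperature Sherrington--Kirkpatrick phase.
Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[Ped25]{Ped}
F.~Pedrotti.
Contractive coupling rates and curvature lower bounds for Markov chains.
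\emph{Ann. Appl. Probab.} 35, 2025.

\bibitem[PS25]{PS25}
F.~Pedrotti and J.~Salez.
A new cutoff criterion for non-negatively curved chains.
arXiv:2501.13079, 2025.

\bibitem[PS26]{PS26}
F.~Pedrotti and J.~Salez.
The local product condition implies cutoff.
arXiv:2607.05345, 2026.

\bibitem[Wan26]{Wang}
S.~Wang.
Optimal mixing of Glauber dynamics for the Sherrington--Kirkpatrick model at $\beta<1/2$.
arXiv:2608.22159, 2026.

\end{thebibliography}

\appendix

\section{Proofs of the facts from Section~\ref{subsec:rho}}\label{app:facts}

\begin{proof}[Proof of Fact~\ref{fact:width}]
Let $W=\lambda_{\max}(J)-\lambda_{\min}(J)\le1$. If $W=0$, then $J^\circ=0$ and $\rho(J)=0$. Otherwise write $J=\lambda_{\min}(J)I+WA$ with $0\preceq A\preceq I$, so that $J^\circ=WA^\circ$. Put $\sigma_i=A_{ii}(1-A_{ii})\in[0,1/4]$. Comparing diagonal entries in $A^2\preceq A$ gives $\sum_{j\ne i}A_{ij}^2\le\sigma_i$. Hence $s_i\le W^2\sigma_i\le\sigma_i\le1/4$, and the left-hand side of~\eqref{eq:rho} is at most $W^2$ times
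\begin{equation}\label{eq:Aform}
\sum_i\Big(\frac3{3-\sigma_i}(A^\circ u)_i^2+\frac{5\sigma_i}{3-2\sigma_i}u_i^2\Big).
\end{equation}

The matrix $B=2A-I$ has norm at most one, and
\[
(A^\circ u)_i=\tfrac12(Bu)_i+\big(\tfrac12-A_{ii}\big)u_i,\qquad\big(\tfrac12-A_{ii}\big)^2=\tfrac14-\sigma_i .
\]
Apply~\eqref{eq:cs} with $\alpha=1/2$ and $\alpha'=1/2-\sigma_i/3$:
\[
\frac3{3-\sigma_i}(A^\circ u)_i^2\le\frac12(Bu)_i^2+\frac{1/4-\sigma_i}{1/2-\sigma_i/3}\,u_i^2
=\frac12(Bu)_i^2+\Big(\frac12-\frac{5\sigma_i}{3-2\sigma_i}\Big)u_i^2 .
\]
So~\eqref{eq:Aform} is at most $\frac12\|Bu\|_2^2+\frac12\|u\|_2^2\le\|u\|_2^2$, and $\rho(J)\le W$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:scalar}]
The statement is invariant under $(a,y)\mapsto(-a,-y)$, so assume $0<y\le1$. Let $\eta=\coth y-1/y$. We use the estimates
\begin{equation}\label{eq:series}
\frac y3-\frac{y^3}{45}\le\eta\le\frac y3,\qquad
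\tanh y\le y-\frac{y^3}3+\frac{2y^5}{15}\le y-\frac{y^3}5,\qquad
\frac{\sinh^2y}{y^2}\le1+\frac{5y^2}{13}.
\end{equation}
The first two follow from Taylor series that alternate with decreasing terms on $(0,1]$. The third holds because $\sinh^2y/y^2$ is a power series in $y^2$ with positive coefficients and $\sinh^21<1.382<18/13$.

Since $\cosh(a-y)=\cosh a\,(\cosh y-m\sinh y)$, we have
\begin{equation}\label{eq:ratio}
\frac{\sqrt v}\kappa=y\coth y-my=1-y(m-\eta).
\end{equation}
Thus $\kappa-\sqrt v=\kappa y(m-\eta)$, and the quantity to be bounded is
\[
F=\kappa^2\Big(\frac{(m-\eta)^2}{m^2+v/12}+\frac{1+|m|}2\Big).
\]

\emph{Case 1: $m\le0$.} By~\eqref{eq:ratio} and~\eqref{eq:series},
\[
\frac v{\kappa^2}\ge(1+y\eta)^2\ge\Big(1+\frac{y^2}3-\frac{y^4}{45}\Big)^2\ge1+\frac{2y^2}3 .
\]
By~\eqref{eq:cs}, $(m-\eta)^2/(m^2+v/12)\le1+12\eta^2/v\le1+4y^2/(3v)$. Also $v(3+|m|)/2\le\frac32+\frac12|m|-\frac32m^2\le\frac53$. Hence
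\[
F\le\frac{5/3+4y^2/3}{1+2y^2/3}=\frac{5+4y^2}{3+2y^2}\le\frac{10}{6-y^2},
\]
where the last step is $(5+4y^2)(6-y^2)=30+19y^2-4y^4\le10(3+2y^2)$.

\emph{Case 2: $0<m\le\eta$.} Here $\kappa^2\le v\le1$ by~\eqref{eq:ratio}. Also $(m-\eta)^2\le\eta^2$ and $m\le1/3$. So $F\le12\eta^2+\frac23\le(4y^2+2)/3$. The product $(4y^2+2)(6-y^2)$ is increasing on $[0,1]$ and equals $30$ at $y=1$, which gives the claim.

\emph{Case 3: $m>\eta$.} Let $\zeta=|\tanh(a-y)|$. Then
\[
\kappa^2=\frac{\sinh^2y}{y^2}(1-\zeta^2),\qquad m\le\tanh y+\zeta,\qquad 0<m-\eta\le m(1-\eta).
\]
By~\eqref{eq:series},
\[
(1-\eta)^2+\frac{1+\tanh y}2\le\frac32-\frac y6+\frac{y^2}9-\frac{y^3}{18}
=\frac32-\frac{y\,(2+(1-y)^2)}{18}\le\frac32-\frac y9 .
\]
Since $\frac32-\frac y9\ge\frac54$ and $\frac12\zeta-\frac54\zeta^2\le\frac1{20}$, we get
\[
F\le\frac{\sinh^2y}{y^2}(1-\zeta^2)\Big(\frac32-\frac y9+\frac\zeta2\Big)\le\Big(1+\frac{5y^2}{13}\Big)\Big(\frac{31}{20}-\frac y9\Big).
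\]
Next, $y(17-5y^2)\le12$ on $[0,1]$, so
\[
\Big(1+\frac{5y^2}{13}\Big)\Big(1-\frac{y^2}6\Big)=1+\frac{y^2(17-5y^2)}{78}\le1+\frac{2y}{13}.
\]
The function $(1+\frac{2y}{13})(\frac{31}{20}-\frac y9)$ is increasing on $[0,1]$ and equals $\frac{259}{156}<\frac53$ at $y=1$. Therefore $(1-y^2/6)F\le5/3$, which is the required bound.
\end{proof}

\end{document}
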